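\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\fin}{{\rm fin}}

\begin{document}

\title[A rank-independent Density Theorem]{A rank-independent Density Theorem for Borel-type and general congruence Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

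\begin{abstract}
We count Maa\ss\ cusp forms on $\GL_n$ that fail to be tempered by at least $\sigma$. For Borel-type congruence subgroups of squarefree level we replace the exponent $1-\frac{2\sigma}{n-1}$ of Sarnak's density hypothesis by $1-2\sigma$. For arbitrary level we obtain $1-\sigma$, and for arbitrary congruence subgroups of $\SL_n(\Z)$ we obtain $1-\frac{n\sigma}{n+1}$. The last two exponents hold jointly in the index and the spectral parameter. The main tool is a uniform decay estimate for the mass of non-tempered cusp forms in the cusp.
\end{abstract}

\maketitle

\section{Introduction}

According to the generalized Ramanujan conjecture, every local component of a unitary cuspidal automorphic representation of $\GL_n$ is tempered. A density theorem is a statistical substitute: it bounds the number of members of a family that miss temperedness by a given amount. In the density theorems obtained from trace formulae, the saving in the exponent tends to zero as $n$ grows. The purpose of this paper is to remove this loss.

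Let $n\geq 3$ and let $\Gamma\subseteq \SL_n(\Z)$ be a congruence subgroup of index $\V_\Gamma$. A Maa\ss\ cusp form on $\Gamma\backslash \SL_n(\R)/{\rm SO}_n(\R)$ has a spectral parameter $\mu\in\C^n$, normalized to be purely imaginary in the tempered case. For $M\geq 1$ let $N_\Gamma(\sigma;M)$ be the dimension of the space spanned by the forms with $\Vert\mu\Vert\leq M$ and $\max_i|\Re\mu_i|\geq\sigma$. By \cite{LRS} it vanishes when $\sigma$ exceeds
\[
\theta=\frac12-\frac1{n^2+1},
\]
and we assume $0\leq\sigma\leq\frac12$ throughout. Weyl's law predicts that $N_\Gamma(0;M)$ has size $\V_\Gamma M^d$, where $d=\frac12(n-1)(n+2)$. The uniform version of Sarnak's density hypothesis \cite{Sa} is therefore the estimate
\begin{equation}\label{eq:sarnak}
N_\Gamma(\sigma;M)\ll_{n,\epsilon}(\V_\Gamma M^d)^{1-\frac{2\sigma}{n-1}+\epsilon}.
\end{equation}

Most earlier results concern fixed $M$. For the Hecke congruence subgroup $\Gamma_0(q)$ of prime level, Blomer \cite{Bl} proved the bound $q^{n-1-4\sigma+\epsilon}$, extending \cite{Iw1,BBM}. Principal congruence subgroups were treated by Assing and Blomer \cite{AB} and by Assing, Blomer and Nelson \cite{ABN}, who reached the exponent $1-\frac{2\sigma}{n-1}(1+\frac1{n+1})$. For level one and finite places, the spectral aspect is studied in \cite{AJ}. Our starting point is the work of Assing \cite{As} on the Borel-type subgroup
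\[
\Gamma_2(q)=\{\gamma\in\SL_n(\Z)\colon \gamma\text{ is upper triangular modulo }q\},
\]
whose index is $q^{\frac{n(n-1)}2+o(1)}$. For prime $q$ and some $K=K(n)$, his main theorem is
\begin{equation}\label{eq:assing}
N_{\Gamma_2(q)}(\sigma;M)\ll_{n,\epsilon}M^K\,\V_{\Gamma_2(q)}^{1-\frac{2\sigma}{n-1}+\epsilon}.
\end{equation}
All these works rest on the Kuznetsov formula. Lichtman and Pascadi \cite{LP} use Rankin--Selberg $L$-functions instead. For $\Gamma_2(q)$ with $q$ squarefree and $M$ fixed, their theorem yields the exponent $\frac{1-2\sigma}{2\sigma}$, which is non-trivial for $\sigma>\frac14$.

Our first result improves on both exponents.

\begin{theorem}\label{th:borel}
Let $q\geq1$, and let $q_2$ be the product of the prime powers $p^e\Vert q$ with $e\geq2$. Then
\[
N_{\Gamma_2(q)}(\sigma;M)\ll_{n,\epsilon}M^{n-1}\,q_2^{\frac{n(n-1)}{2}\sigma}\,(qM)^{\frac{n(n-1)}2(1-2\sigma)+\epsilon}.
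\]
In particular,
\[
N_{\Gamma_2(q)}(\sigma;M)\ll_{n,\epsilon}
\begin{cases}
M^{d-n(n-1)\sigma+\epsilon}\,\V_{\Gamma_2(q)}^{1-2\sigma+\epsilon}&\text{ for squarefree }q,\\[2pt]
(\V_{\Gamma_2(q)}M^d)^{1-\sigma+\epsilon}&\text{ for all }q.
\end{cases}
\]
\end{theorem}

Thus the saving $q^{n\sigma}$ in \eqref{eq:assing} becomes $q^{n(n-1)\sigma}$. Moreover the uniform hypothesis \eqref{eq:sarnak}, which is left open in \cite{As}, holds for Borel-type subgroups of every level.

Theorem~\ref{th:borel} is deduced from a result for all congruence subgroups. Let $U$ be the group of upper triangular unipotent matrices, and let
\[
h_\Gamma=\sharp\big(U(\Z)\backslash\SL_n(\Z)/\Gamma\big).
\]
Up to a factor of at most $2^{n-1}$, this is the number of minimal cusps of $\Gamma$.

\begin{theorem}\label{th:general}
For every congruence subgroup $\Gamma\subseteq\SL_n(\Z)$ we have
\begin{equation}\label{eq:cuspform}
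N_\Gamma(\sigma;M)\ll_{n,\epsilon}M^{d-n(n-1)\sigma+\epsilon}\,\V_\Gamma^{1-2\sigma+\epsilon}\,h_\Gamma^{2\sigma}
\end{equation}
and
\begin{equation}\label{eq:allgroups}
N_\Gamma(\sigma;M)\ll_{n,\epsilon}(\V_\Gamma M^d)^{1-\frac{n}{n+1}\sigma+\epsilon}.
\end{equation}
\end{theorem}

For $n\geq4$ the bound \eqref{eq:allgroups} is stronger than \eqref{eq:sarnak}. If $\Gamma\supseteq\Gamma_2(q)$ with $q$ squarefree, then $h_\Gamma\ll q^\epsilon$. So \eqref{eq:cuspform} gives the exponent $1-2\sigma$ for all parahoric levels, and for instance $N_{\Gamma_0(q)}(\sigma;M)\ll_M q^{(n-1)(1-2\sigma)+\epsilon}$.

\begin{remark}
The conjectured truth is $N_\Gamma(\sigma;M)=0$ for $\sigma>0$. We do not prove this, and we do not improve on $\theta$. Larger constants in our exponents would do so. A form of level one is counted for every $q$, so the exponent $1-c\sigma$ for $\Gamma_2(q)$ implies $\sigma\leq1/c$ for all such forms. On the principal congruence subgroup of level $q$ it gives rise to at least $q^{n(n-1)/2}$ forms, so the exponent $1-c\sigma$ for all $\Gamma$ implies $\sigma\leq\frac{n+2}{2c(n+1)}$. Hence an absolute constant $c>2$ in the squarefree case of Theorem~\ref{th:borel}, or $c>1$ in \eqref{eq:allgroups}, would bound the exponents of level one forms away from $\frac12$ independently of $n$.
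\end{remark}

We use no trace formula. The proofs rest on the following decay estimate. For $g\in\GL_n(\A)$ put
\[
H(g)=\max_{0\neq x\in\Q^n}\frac{|\det g|_\A}{\Vert xg\Vert_\A^n}.
\]

\begin{theorem}\label{th:decay}
Let $v$ be a place of $\Q$. Let $\phi$ be a finite sum of cusp forms on $\R_{>0}\GL_n(\Q)\backslash\GL_n(\A)$. Suppose that each summand is spherical at $v$ and lies in a cuspidal representation whose parameter at $v$ satisfies $\max_i|\Re\mu_i|\geq\sigma$. Then for $X\geq1$ we have
\[
\int_{H(g)\geq X}|\phi(g)|^2\,dg\ll_{n,v,\epsilon}X^{-2\sigma+\epsilon}\Vert\phi\Vert^2.
\]
\end{theorem}

The constant is independent of the level, of the spectral parameters and of the number of summands.

\section{Sketch of the Proof}

Consider $\Gamma_2(q)$ with $q$ prime and $M$ fixed, and put $\V=q^{n(n-1)/2}$. Suppose that $N$ representations are non-tempered by at least $\sigma$. Each contains a unit vector whose Whittaker function is concentrated where all simple roots have size $q$. This region has height $\V$ and carries mass about $1/\V$. The $N$ Whittaker functions are nearly proportional there. So a suitable sum of the vectors has squared norm $N$, but mass $N^2/\V$ at height $\V$. Theorem~\ref{th:decay} then gives $N\ll\V^{1-2\sigma+\epsilon}$. For $n=2$, bounding Fourier coefficients by the mass above a horocycle is classical, see \cite[Chapter~3]{Iw2}.

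Theorem~\ref{th:decay} is an estimate in the style of Agmon \cite{Ag}: an eigenfunction decays exponentially in a region whose local spectrum misses its eigenvalue. Outside a compact set, the automorphic quotient is locally modelled on $P(\Q)\backslash\GL_n(\A)$ for a maximal parabolic subgroup $P$. A variant of the Fourier expansion of Piatetski-Shapiro and Shalika shows that functions on this space with vanishing constant terms have tempered spectrum (Lemma~\ref{lm:tempered}).

The difficulty is that localizing a cusp form to such a region creates new constant terms. Up to sign, these are the constant terms of the part that was cut off. We control them by two devices. First, we use the system of heights of Eskin, Margulis and Mozes \cite{EMM} to make the cut far up in the cusp. Second, we apply a multiplier that annihilates the non-generic spectrum, after which the constant term maps are bounded on $L^2$ (Lemma~\ref{lm:constant}). Removing part of the spectrum by a multiplier is an idea of Lindenstrauss and Venkatesh \cite{LV}.

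For general level and spectral parameter we show that a representation $\pi$ has a Whittaker function concentrated at a height equal to the square root of the conductor of $\pi\times\tilde\pi$. At finite places this follows from the local functional equation, applied to a $K$-type of Schneider and Zink. The functional equation is used in a related way by Lapid \cite{Lap} to bound supports. At infinity we use Stade's formula, as do Brumley and Templier \cite{BT} in their study of large values in the cusp. The outcome is a density theorem for each inertial class (Theorem~\ref{th:inertial}). Summing over the classes produces $\V_\Gamma$ and $h_\Gamma$, and $h_\Gamma$ is estimated in Section~\ref{sec:app}.

\section{Notation}

Implied constants may depend on $n$, on $\epsilon$ and on a fixed place $v$. The value of $\epsilon$ may change from line to line.

\subsection{Groups, Measures and Characters}

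The group $G=\GL_n$ acts on row vectors from the right. Let $T$ be the diagonal torus, $B=UT$, $\delta_B(t)=\prod_{i<j}|t_i/t_j|$, and let $w_l$ be the long Weyl element. We write $Z_+$ for the positive real scalars, $K_\infty={\rm SO}_n(\R)$, $K_p=G(\Z_p)$ and $K_\fin=\prod_pK_p$. The principal congruence subgroup of level $q$ in $K_p$ is $K_p(q)$. Compact groups and adelic quotients of unipotent groups have volume one, and $dg=\delta_B(t)^{-1}du\,dt\,dk$.

For a subgroup $\Lambda\subseteq G(\Q)$ we write $\Vert\cdot\Vert_\Lambda$ for the norm of $L^2(Z_+\Lambda\backslash G(\A))$. We abbreviate $\Vert\cdot\Vert_P=\Vert\cdot\Vert_{P(\Q)}$, $\Vert\cdot\Vert=\Vert\cdot\Vert_G$ and $[G]=Z_+G(\Q)\backslash G(\A)$.

Let $E_k\subseteq\Q^n$ be the span of the last $k$ basis vectors, $P_k$ its stabilizer and $U_k$ the unipotent radical of $P_k$. The constant term of $f$ along $U_k$ is
\[
f_{(k)}(g)=\int_{U_k(\Q)\backslash U_k(\A)}f(ug)\,du.
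\]

For $y=(y_1,\ldots,y_{n-1})$ let $\iota(y)={\rm diag}(y_1\cdots y_{n-1},\,y_2\cdots y_{n-1},\ldots,y_{n-1},1)$. We put $\det(y)=\det\iota(y)=\prod_jy_j^j$, and equip $\R_{>0}^{n-1}$ with the measure $d^*y=\delta_B(\iota(y))^{-1}\prod_jdy_j/y_j$.

Let $\psi$ be the standard character of $\Q\backslash\A$, with $\psi_\infty(x)=e(x)=e^{2\pi ix}$. Whittaker functions are taken with respect to $\boldsymbol\psi(u)=\psi(u_{1,2}+\ldots+u_{n-1,n})$.

\subsection{Heights}

For a subspace $E\subseteq\Q^n$ with basis $x_1,\ldots,x_k$, $k\geq 1$, put
\[
\Delta_E(g)=\Vert(x_1\wedge\ldots\wedge x_k)g\Vert_\A,\qquad H_E(g)=|\det g|_\A\,\Delta_E(g)^{-n/k}.
\]
Here $\Vert\cdot\Vert_\A$ is the product of the Euclidean norm at infinity and the maximum norms at the primes. So $\Delta_E(g)$ is the covolume of the intersection of $E$ with the Euclidean lattice defined by $g$, and $H_E(\gamma g)=H_{E\gamma}(g)$ for $\gamma\in G(\Q)$. With $\Delta_0=1$ we have
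\begin{equation}\label{eq:submod}
\Delta_{E+E'}\,\Delta_{E\cap E'}\leq\Delta_E\,\Delta_{E'},
\end{equation}
see \cite[Lemma~5.6]{EMM}. If $E\subseteq E_j$ or $E\supseteq E_j$, then $U_j$ acts unipotently on $E$. In this case $H_E$ is left $U_j(\A)$-invariant.

\subsection{Representations and Multipliers}\label{sec:mult}

Cuspidal representations $\pi$ are taken in $L^2([G])$. An irreducible representation with a $K_v$-fixed vector is a constituent of the representation unitarily induced from $t\mapsto\prod_i|t_i|_v^{\mu_i}$, up to a sign twist if $v=\infty$. We call $\mu$ its parameter. For $\pi_v$ we denote it by $\mu_v(\pi)$ and put $\sigma_v(\pi)=\max_i|\Re\mu_i|$. Unitarity implies $\{\overline{\mu_i}\}=\{-\mu_i\}$ and $|\Re\mu_i|\leq\frac{n-1}2$. For cuspidal $\pi$, the results of \cite{LRS,MS} give $\sigma_v(\pi)\leq\theta$ and, at every prime,
\begin{equation}\label{eq:LRS}
L(s,\pi_p\times\tilde\pi_p)^{-1}=\prod_{i=1}^{n^2}(1-\alpha_ip^{-s})\quad\text{with }|\alpha_i|\leq p^{2\theta}.
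\end{equation}

Let $\kappa(\mu)=\sum_\eta c_\eta e^{\langle\eta,\mu\rangle}$ be a finite sum which is symmetric in $\mu$. Here $\eta\in\R^n$, and $\eta\in(\log p)\Z^n$ if $v=p$. There is a compactly supported bi-$K_v$-invariant distribution which acts by $\kappa(\mu)$ on spherical vectors of parameter $\mu$. It lives on $G(\Q_p)$, respectively on $G(\R)^+/Z_+$. It is supported on the double cosets $K_vtK_v$ for which $(\log|t_i|_v)_i$ lies in the convex hull of the exponents $\eta$. This follows from the Satake isomorphism if $v=p$, and from the spherical Paley--Wiener theorem for convex sets \cite{An,Op} if $v=\infty$. Let $\sT(\kappa)$ denote its action by right translation. On the $K_v$-fixed vectors of a unitary representation, the norm of $\sT(\kappa)$ is the supremum of $|\kappa|$ over the spectrum.

Put $\ell=p$ if $v=p$ and $\ell=2$ if $v=\infty$. For $Y\in\{\ell,\ell^2,\ldots\}$ define
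\[
\sT_Y=\sT\Big(\sum_iY^{-\mu_i}\Big),\qquad\sD=\sT\Big(\prod_{i\neq j}(\ell^{\mu_i-\mu_j}-\ell)\Big).
\]
In every unitary representation $\Vert\sD\Vert\ll1$ and $\Vert\sT_Y\Vert\leq nY^n$. In a tempered one $\Vert\sT_Y\Vert\leq n$. Elements $x$ in the support of $\sT_Y$ are represented by matrices with singular values at most $1$ and $|\det x|_v=1/Y$. Hence there is $r_0=r_0(n,v)$ such that for all $E$ and $g$
\begin{equation}\label{eq:speed}
\begin{aligned}
H_E(gx)&\geq H_E(g)/Y&&\text{for $x$ in the support of }\sT_Y,\\
|\log H_E(gx)-\log H_E(g)|&\leq r_0&&\text{for $x$ in the support of }\sD.
\end{aligned}
\end{equation}

\section{On Parabolic Covers and Constant Terms}

The first lemma says that, on a parabolic cover, only the constant terms can prevent the spectrum from being tempered.

\begin{lemma}\label{lm:tempered}
Let $1\leq k\leq n-1$, and let $f\in L^2(Z_+P_k(\Q)\backslash G(\A))$ be $K_v$-invariant. Then
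\[
\Vert\sT_Yf\Vert_{P_k}\ll\Vert f\Vert_{P_k}+Y^n\sum_{j=1}^{n-1}\Vert f_{(j)}\Vert_{P_k\cap P_j}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a Fourier expansion.} A \emph{datum} $\cD=(F,\xi)$ consists of a flag
\[
0=F_{a-1}\subsetneq F_a\subsetneq\ldots\subsetneq F_b\subsetneq F_{b+1}=\Q^n,\qquad a\leq0\leq b,\quad F_0=E_k,
\]
and linear maps $\xi_i\colon V_i\to V_{i+1}$ for $a\leq i\leq b$, where $V_i=F_i/F_{i-1}$. Let $P_F$ be the stabilizer of $F$, with unipotent radical $U_F$ and Levi quotient $M_F=\prod_i\GL(V_i)$. For $u\in U_F(\A)$, the endomorphism $u-1$ induces maps $u_i\colon V_{i+1}\otimes\A\to V_i\otimes\A$. The characters of $U_F(\Q)\backslash U_F(\A)$ are exactly the functions $\psi_\cD(u)=\psi(\sum_i{\rm tr}(\xi_i\circ u_i))$. Put
\[
f_\cD(g)=\int_{U_F(\Q)\backslash U_F(\A)}f(ug)\overline{\psi_\cD(u)}\,du.
\]

Call $\cD$ \emph{initial} if $a=b=0$, and \emph{degenerate} if $\xi_a=0$ or $\xi_b=0$. The \emph{successors} of a non-degenerate datum are defined as follows.
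\begin{itemize}
\item If $\xi_b$ is not surjective, insert the preimage of its image into the flag. Regard $\xi_b$ as a map onto the new $V_{b+1}$, and add an arbitrary map $\xi_{b+1}$.
\item If $\xi_b$ is surjective and $\xi_a$ is not injective, insert $\ker\xi_a$ into the flag. Regard $\xi_a$ as a map on the new $V_a$, and add an arbitrary map $\xi_{a-1}$.
\end{itemize}
All remaining data, including the degenerate ones, are called \emph{terminal}.

The successors $\cD'$ of $\cD$ share one flag $F'$, which is canonically attached to $\cD$. The quotient $U_{F'}/U_F$ is a vector group, and the $\psi_{\cD'}$ are exactly the extensions of $\psi_\cD$. Let $\Lambda$ be a group with $U_{F'}(\Q)\subseteq\Lambda\subseteq P_k(\Q)$, and let $\Lambda_\cD$ be the stabilizer of $\cD$ in $\Lambda$. Then $\Lambda_\cD$ contains $U_{F'}(\Q)$ as a normal subgroup. For left $\Lambda$-invariant $\varphi$, Parseval's identity and unfolding give
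\begin{equation}\label{eq:parseval}
\Vert\varphi_\cD\Vert^2_{\Lambda_\cD}=\sum_{\cD'\bmod\Lambda_\cD}\Vert\varphi_{\cD'}\Vert^2_{\Lambda_{\cD'}}.
\end{equation}
In the same way, $\Vert\varphi\Vert_\Lambda^2$ is the sum of $\Vert\varphi_\cD\Vert^2_{\Lambda_\cD}$ over the initial data modulo $\Lambda$.

Now take $\Lambda=P_k(\Q)$ and iterate. The process stops, since the flag grows at each step. Fourier coefficients commute with right translation, so
\begin{equation}\label{eq:expansion}
\Vert f\Vert_{P_k}^2=\sum_\cD\Vert f_\cD\Vert^2_{\Lambda_\cD},\qquad\Vert\sT_Yf\Vert_{P_k}^2=\sum_\cD\Vert\sT_Yf_\cD\Vert^2_{\Lambda_\cD}.
\end{equation}
The sums run over the $\Lambda$-orbits of terminal data that descend from initial ones. There are $O(1)$ orbits, because a chain of linear maps between spaces of given dimensions has only finitely many isomorphism types.

\emph{Step 2: degenerate terms.} Suppose $\xi_i=0$, and let $j=\dim F_i$. The space $F_i$ contains $E_k$ or is contained in it. After moving $\cD$ by $P_k(\Q)$ we may therefore assume $F_i=E_j$. Then $\psi_\cD$ is trivial on $U_j(\A)$, so that $f_\cD=(f_{(j)})_\cD$. The group $(P_k\cap P_j)(\Q)$ contains $\Lambda_\cD$, and it contains the rational unipotent radicals attached to $\cD$ and its predecessors. Apply \eqref{eq:parseval} to this group and to $\varphi=f_{(j)}$ along the chain leading to $\cD$, and discard the other terms. This gives
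\[
\Vert\sT_Yf_\cD\Vert_{\Lambda_\cD}\leq nY^n\Vert f_\cD\Vert_{\Lambda_\cD}\leq nY^n\Vert f_{(j)}\Vert_{P_k\cap P_j}.
\]

\emph{Step 3: non-degenerate terms.} By construction, $\xi_i$ is now surjective for all $i\geq0$ and injective for all $i\leq0$. The image $L$ of $\Lambda_\cD$ in $M_F(\Q)$ consists of tuples $(g_i)$ compatible with all $\xi_i$. Such a tuple is determined by $g_0$. As $\xi_0$ is bijective, it is also determined by $g_1$.

Fix $i$ and write $M_F=\GL(V_i)\times M'$. By the above, $Z_+L$ projects isomorphically onto a closed subgroup of $M'(\A)$. So $Z_+L\backslash M_F(\A)$ is measurably the product of $\GL(V_i)(\A)$ and a fundamental domain in $M'(\A)$. Hence the restriction of $L^2(Z_+L\backslash M_F(\A))$ to $\GL(V_i)(\Q_v)$ is a multiple of the regular representation. This holds for every $i$, so the representation of $M_F(\Q_v)$ is tempered. Parabolic induction preserves temperedness. Therefore
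\[
L^2(Z_+\Lambda_\cD U_F(\A)\backslash G(\A))={\rm Ind}_{P_F(\A)}^{G(\A)}L^2(Z_+L\backslash M_F(\A))
\]
is tempered at $v$.

The $K_v$-invariant function $|f_\cD|$ lies in this space. Let $R$ denote right translation and $\Xi$ the Harish-Chandra function. By \cite[Theorem~2]{CHH} we have, for $x\in\SL_n(\Q_v)$,
\[
|\langle R(x)f_\cD,f_\cD\rangle|\leq\langle R(x)|f_\cD|,|f_\cD|\rangle\leq\Xi(x)\Vert f_\cD\Vert^2_{\Lambda_\cD}.
\]
So this coefficient lies in $L^{2+\epsilon}$ for every $\epsilon>0$. By \cite[Theorem~1]{CHH}, $f_\cD$ generates a tempered representation. Thus $\Vert\sT_Yf_\cD\Vert_{\Lambda_\cD}\leq n\Vert f_\cD\Vert_{\Lambda_\cD}$, and the lemma follows from \eqref{eq:expansion}.
\end{proof}

The constant term is not a bounded operator on $L^2([G])$, as the constant function shows. The operator $\sD$ repairs this.

\begin{lemma}\label{lm:constant}
For $K_v$-invariant $\phi\in L^2([G])$ and $1\leq j\leq n-1$ we have
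\[
\Vert(\sD\phi)_{(j)}\Vert_{P_j}\ll\Vert\phi\Vert.
\]
\end{lemma}

\begin{proof}
By Langlands' theorem \cite[Theorem~7.2]{Ar}, $L^2([G])$ is a direct integral of representations unitarily induced from discrete automorphic representations of Levi subgroups. Let $L^2_{\rm gen}$ be the part where the inducing representation is cuspidal. By \cite{MW1}, a discrete non-cuspidal representation of $\GL_m$ is a quotient of $\tau|\cdot|^{\frac{b-1}2}\times\tau|\cdot|^{\frac{b-3}2}\times\ldots\times\tau|\cdot|^{\frac{1-b}2}$ with $\tau$ cuspidal and $b\geq2$. So every parameter at $v$ occurring in the complement of $L^2_{\rm gen}$ has two entries with difference $1$. Hence $\sD\phi\in L^2_{\rm gen}$, and it suffices to show that the constant term is bounded on $L^2_{\rm gen}$.

By the same theorem, an element of $L^2_{\rm gen}$ is a sum, over the standard parabolic subgroups $P$, of wave packets $\int E(\cdot,\varphi(\nu),\nu)\,d\nu$. Here $\nu$ runs over the imaginary axis, $\varphi$ has values in the space induced from cusp forms, and $\Vert\varphi\Vert_{L^2}$ is at most a constant times the norm of the given element. The constant term is continuous from $L^2$ to $L^2_{\rm loc}$. By Fatou's lemma we may therefore assume that $\varphi$ is smooth and compactly supported, with values in a finite-dimensional space.

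By \cite[II.1.7]{MW2} we have
\[
E(\cdot,\varphi,\nu)_{(j)}=\sum_wE^{P_j}(\cdot,M(w,\nu)\varphi,w\nu).
\]
The sum has at most $n!$ terms, and $E^{P_j}$ is the Eisenstein series on the Levi subgroup of $P_j$. The operators $M(w,\nu)$ are unitary. By Langlands' theorem for this Levi subgroup, and Plancherel's theorem on its centre, the integral of each term over $\nu$ has norm $O(\Vert\varphi\Vert_{L^2})$ with respect to $\Vert\cdot\Vert_{P_j}$.
\end{proof}

\section{On the Mass of non-tempered Cusp Forms}

In this section we prove Theorem~\ref{th:decay}. For a parameter $A\geq1$ put
\[
\lambda_E(g)=\log H_E(g)-A(n-\dim E),\qquad\lambda(g)=\max_{E\neq0}\lambda_E(g).
\]
Then $\lambda$ is a continuous $K_v$-invariant function on $[G]$. We have $\lambda_{\Q^n}=0$ and $\log H<\lambda+nA$.

\begin{lemma}\label{lm:unique}
Let $t\in\R$ and $\lambda(g)\leq t+A/n$. Then in each dimension there is at most one $E$ with $\lambda_E(g)>t$.
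\end{lemma}

\begin{proof}
Suppose that $E\neq E'$ are two such subspaces of dimension $k$. Write $\dim(E+E')=k+i$, where $i\geq1$. By \eqref{eq:submod},
\[
2k\lambda\geq(k+i)\lambda_{E+E'}+(k-i)\lambda_{E\cap E'}\geq k(\lambda_E+\lambda_{E'})+2Ai^2>2kt+2A.
\]
The term involving $E\cap E'$ is omitted if $i=k$. This contradicts the assumption.
\end{proof}

\begin{prop}\label{prop:step}
Let $\phi\in L^2([G])$ be cuspidal and $K_v$-invariant. Let $t\geq0$ and $t_1=t-\log Y-r_0$. Then
\[
\Vert\one_{\lambda>t}\,\sT_Y\sD\phi\Vert\ll\Vert\one_{\lambda>t_1}\phi\Vert+Y^n\Vert\one_{\lambda>t_1+A/n}\,\phi\Vert,
\]
with an implied constant depending only on $n$ and $v$.
\end{prop}

\begin{proof}
Put $\phi_2=\one_{\lambda>t_1+A/n}\,\phi$ and $\phi_1=\phi-\phi_2$. We have $\Vert\sT_Y\sD\phi_2\Vert\ll Y^n\Vert\phi_2\Vert$, so it remains to treat $\phi_1$. As $t\geq0$, the condition $\lambda(g)>t$ forces $\lambda_E(g)>t$ for some proper subspace $E$. Write $\lambda_k=\lambda_{E_k}$. Unfolding and \eqref{eq:speed} give
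\begin{equation}\label{eq:unfold}
\Vert\one_{\lambda>t}\,\sT_Y\sD\phi_1\Vert^2\leq\sum_{k=1}^{n-1}\Vert\one_{\lambda_k>t}\,\sT_Y\sD\phi_1\Vert_{P_k}^2\leq\sum_{k=1}^{n-1}\Vert\sT_Yf^k\Vert^2_{P_k},
\end{equation}
where $f^k=\one_{\lambda_k>t_1+r_0}\,\sD\phi_1$. We estimate the right hand side by Lemma~\ref{lm:tempered}.

First, \eqref{eq:speed} and Lemma~\ref{lm:unique} show that
\begin{align*}
\Vert f^k\Vert_{P_k}^2\ll\Vert\one_{\lambda_k>t_1}\phi_1\Vert^2_{P_k}&=\int_{[G]}|\phi_1(g)|^2\,\sharp\{E\colon\dim E=k,\ \lambda_E(g)>t_1\}\,dg\\
&\leq\Vert\one_{\lambda>t_1}\phi\Vert^2.
\end{align*}

Next, $\lambda_k$ is left $U_j(\A)$-invariant, so $f^k_{(j)}=\one_{\lambda_k>t_1+r_0}(\sD\phi_1)_{(j)}$. Hence
\[
\Vert f^k_{(j)}\Vert^2_{P_k\cap P_j}=\int_{Z_+P_j(\Q)\backslash G(\A)}|(\sD\phi_1)_{(j)}(g)|^2\,m(g)\,dg,
\]
where $m(g)$ is the number of $E$ in the $P_j(\Q)$-orbit of $E_k$ with $\lambda_E(g)>t_1+r_0$. Each such $E$ contains $E_j$ or is contained in it, so $m$ is left $U_j(\A)$-invariant. By \eqref{eq:speed}, $\sD\phi_1$ is supported in $\{\lambda\leq t_1+r_0+A/n\}$. If $(\sD\phi_1)_{(j)}(g)\neq0$, then $ug$ lies in this set for some $u\in U_j(\A)$. In that case Lemma~\ref{lm:unique} gives $m(g)=m(ug)\leq1$.

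Finally, $\sD\phi$ is cuspidal, so $(\sD\phi_1)_{(j)}=-(\sD\phi_2)_{(j)}$. By Lemma~\ref{lm:constant} we get
\[
\Vert f^k_{(j)}\Vert_{P_k\cap P_j}\leq\Vert(\sD\phi_2)_{(j)}\Vert_{P_j}\ll\Vert\phi_2\Vert.
\]
Inserting the two bounds in Lemma~\ref{lm:tempered} and \eqref{eq:unfold} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
We may assume $\sigma\geq2\epsilon$. Write $\phi=\sum_\pi\phi_\pi$ with distinct cuspidal $\pi$. The first $n$ power sums of $n$ complex numbers vanish simultaneously only at the origin. By compactness there is $c=c(n)>0$ such that for each $z\in\C^n$ some $m\in\{1,\ldots,n\}$ satisfies $|\sum_iz_i^m|\geq c\max_i|z_i|^m$.

Let $Y_0$ be a power of $\ell$ to be chosen, and apply this to $z_i=Y_0^{-\mu_i}$ with $\mu=\mu_v(\pi)$. After splitting $\phi$ into $n$ orthogonal pieces, we may assume that the same $m$ works for all $\pi$. Put $Y=Y_0^m$. Then $\sT_Y$ acts on each $\phi_\pi$ by a scalar of modulus at least $cY^\sigma$. Since $2\theta<1$, the operator $\sD$ acts by a scalar of modulus $\gg1$. So $\sT_Y\sD$ is invertible on the span $\mathcal E$ of the $\phi_\pi$, and its inverse has norm $O(Y^{-\sigma})$.

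Let $w(t)\leq1$ be the norm of the map $\mathcal E\to L^2([G])$ given by multiplication with $\one_{\lambda>t}$. Proposition~\ref{prop:step} gives $C=C(n,v)$ such that
\[
w(t)\leq CY^{-\sigma}w(t_1)+CY^nw(t_1+A/n)\qquad(t\geq0).
\]
Put $S=\sup_{t\in\R}e^{(\sigma-\epsilon)t}w(t)$. This is finite, because $\mathcal E$ is finite-dimensional and cusp forms decay rapidly. For $t\geq0$ we obtain
\[
e^{(\sigma-\epsilon)t}w(t)\leq Ce^{r_0}\big(Y^{-\epsilon}+Y^{n+1}e^{-\epsilon A/n}\big)S.
\]
Choose first $Y_0$ and then $A$, in terms of $n$, $v$ and $\epsilon$ only, so that the right hand side is at most $S/2$. For $t<0$ the left hand side is at most $1$. Hence $S\leq\max(1,S/2)$, that is $S\leq1$. The theorem follows, since $H\geq X$ implies $\lambda>\log X-nA$.
\end{proof}

\section{On $p$-adic Whittaker Functions}

In this section we work over $\Q_p$ and write $K=K_p$. All implied constants are independent of $p$.

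An irreducible generic representation has the form $\pi=\delta_1\times\ldots\times\delta_m$ with essentially square-integrable $\delta_i$ \cite[Theorem~9.7]{Ze}. Each $\delta_i$ is a generalized Steinberg representation ${\rm St}_{l_i}(\tau_i)$ with $\tau_i$ supercuspidal. The \emph{inertial class} $\s$ of $\pi$ consists of the irreducible representations obtained by twisting each $\delta_i$ by an unramified character. The restriction $\pi|_K$ and the conductor of $\pi\times\tilde\pi$ depend only on $\s$. We denote the square root of this conductor by $Q(\s)$.

Fix one unitary supercuspidal representation in each orbit under unramified twists. Let $\pi_\s$ be the tempered member of $\s$ whose $\tau_i$ are among these.

\begin{lemma}\label{lm:types}
For every irreducible smooth representation $\rho$ of $K$ we have
\begin{equation}\label{eq:planch}
\sum_\s Q(\s)\dim{\rm Hom}_K(\rho,\pi_\s)\asymp\dim\rho.
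\end{equation}
Furthermore, each $\pi_\s|_K$ has an irreducible constituent $\rho_\s$ with $\dim\rho_\s\ll Q(\s)$.
\end{lemma}

\begin{proof}
The tempered members of $\s$ are parametrized by a compact torus of dimension $m$. Up to a factor $\asymp1$, the Plancherel density with respect to its probability Haar measure is
\[
\lim_{s\to0^+}\zeta_p(s)^m|\gamma(s,\pi\times\tilde\pi,\psi_p)|=Q(\s)\,|L(1,\pi\times\tilde\pi)|\lim_{s\to0^+}\frac{\zeta_p(s)^m}{|L(s,\pi\times\tilde\pi)|}.
\]
This formula is due to Harish-Chandra, Shahidi and Silberger--Zink; see \cite[Section~2.13]{BP}, and \cite{AP} for explicit constants. We have $|L(1,\pi\times\tilde\pi)|\asymp1$. The last limit is a constant $\asymp1$ times $O(1)$ factors $|1-\alpha z|$, where $|\alpha|\leq1$ and $z$ is a non-trivial character of the torus. The product of these factors is bounded, and its mean is at least $1$ by Jensen's inequality. So $\s$ has Plancherel measure $\asymp Q(\s)$. Now \eqref{eq:planch} is the Plancherel formula for the conjugate of the character of $\rho$, extended by zero.

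For $\rho_\s$ we take the $K$-type of Schneider and Zink \cite{SZ}. We use the following properties, see \cite[Theorem~3.7 and Section~6]{Sh}. It occurs in $\pi_\s$. If it occurs in $\pi_{\s'}$, then $\s'$ lies in the same Bernstein component as $\s$, and for each $\tau$ the partition $(l_i')$ of $\s'$ is dominated by the partition $(l_i)$ of $\s$. Its multiplicity is then a product of Kostka numbers, hence $O(1)$.

There are $O(1)$ such classes $\s'$. Within a Bernstein component, the conductor exponent of $\pi\times\tilde\pi$ is a constant minus $\sum_\tau t_\tau\sum_{i,j}\min(l_i,l_j)$. Here $t_\tau$ is the number of unramified self-twists of $\tau$, and $i,j$ run over the parts belonging to $\tau$ \cite[Section~4]{AP}. The inner sum increases when the partition is lowered in the dominance order. Hence $Q(\s')\leq Q(\s)$, and \eqref{eq:planch} gives $\dim\rho_\s\ll Q(\s)$.
\end{proof}

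For $\br\in\Z^{n-1}$ put
\[
a_\br=\iota(p^{-r_1},\ldots,p^{-r_{n-1}}),\qquad X_\br=|\det a_\br|_p=\prod_jp^{jr_j}.
\]
Let $m_\br(\rho)$ be the multiplicity in $\rho$ of the character $u\mapsto\boldsymbol\psi_p(a_\br ua_\br^{-1})$ of $U(\Z_p)$. It depends only on $\br^+=(\max(r_j,0))_j$.

\begin{lemma}\label{lm:orbits}
For every finite-dimensional smooth representation $\rho$ of $K$ we have
\[
\sum_{\br\in\Z_{\geq0}^{n-1}}X_\br\,m_\br(\rho)\leq4\dim\rho.
\]
\end{lemma}

\begin{proof}
Let $C_j\cong\Z_p^j$ be the subgroup of $U(\Z_p)$ with off-diagonal entries only in column $j+1$. Let $V$ be a representation of $\GL_j(\Z_p)\ltimes C_j$. For $r\geq0$ let $V_r$ be the eigenspace of $C_j$ for $x\mapsto\psi_p(p^{-r}x_j)$. These characters lie in distinct $\GL_j(\Z_p)$-orbits, of size at least $(1-p^{-j})p^{jr}$. Hence
\[
\dim V\geq(1-p^{-j})\sum_{r\geq0}p^{jr}\dim V_r.
\]
Each $V_r$ is stable under $\GL_{j-1}(\Z_p)\ltimes C_{j-1}$. Apply the inequality successively for $j=n-1,\ldots,1$, and use $\prod_{j\geq1}(1-2^{-j})>\frac14$.
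\end{proof}

Let $\pi,\pi'$ be unitary and generic, with Whittaker functions $W,W'$. Let $e_n$ be the last basis vector and put
\[
\Psi(s,W,W')=\int_{U(\Q_p)\backslash G(\Q_p)}W(g)\overline{W'(g)}\,\one_{\Z_p^n}(e_ng)|\det g|^s\,dg.
\]
In Iwasawa coordinates,
\begin{equation}\label{eq:mass}
\Psi(s,W,W)=\zeta_p(ns)\sum_\br\omega_\br(W)X_\br^{s-1},\qquad\omega_\br(W)=\frac{X_\br}{\delta_B(a_\br)}\int_K|W(a_\br k)|^2dk.
\end{equation}

\begin{lemma}\label{lm:range}
Suppose that all irreducible constituents of the $K$-modules generated by $W$ and $W'$ have dimension at most $R$. Let $\mathfrak c\geq1$ be the conductor of $\pi\times\tilde\pi'$. Then
\[
\frac{\Psi(s,W,W')}{L(s,\pi\times\tilde\pi')}=\sum_{\substack{X\in p^\Z\\ \mathfrak c/(4R)\leq X\leq4R}}c_XX^s
\]
for certain $c_X\in\C$.
\end{lemma}

\begin{proof}
By \cite[Theorem~2.7]{JPSS} the left hand side is a finite sum $\mathcal P(s)=\sum_Xc_XX^s$. It satisfies $\tilde{\mathcal P}(1-s)=\varepsilon_0\,\mathfrak c^{\frac12-s}\mathcal P(s)$ with a constant $\varepsilon_0\neq0$. Here $\tilde{\mathcal P}$ is formed in the same way from $W(w_l\,{}^tg^{-1})$ and $W'(w_l\,{}^tg^{-1})$.

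If $W(a_\br k)\neq0$ for some $k\in K$, then evaluation at $a_\br$ shows that $m_\br(\rho)\geq1$ for one of the constituents $\rho$. Lemma~\ref{lm:orbits} gives $X_\br\leq X_{\br^+}\leq4R$. Since $L(s,\pi\times\tilde\pi')^{-1}$ is a polynomial in $p^{-s}$, only $X\leq4R$ occur in $\mathcal P$. The same holds for $\tilde{\mathcal P}$. By the functional equation, $X$ occurs in $\mathcal P$ only if $\mathfrak c/X$ occurs in $\tilde{\mathcal P}$.
\end{proof}

For the $K$-type $\rho_\s$ the two ends of this range are of the same size. This locates the Whittaker function.

\begin{prop}\label{prop:local}
There is $c_0=c_0(n)>0$ with the following property. For each class $\s$ there is a set $\mathcal B(\s)$ of $O(1)$ pairs $(\br,\Phi)$, with $\Phi$ a unit vector in $L^2(K)$, such that:
\begin{enumerate}
\item Every pair satisfies $X_\br\asymp Q(\s)$, and $p^{r_j}\geq c_0$ for all $j$.
\item If $\pi\in\s$ is a local component of a cuspidal representation, then there are a Whittaker function $W$ of $\pi$ and a pair $(\br,\Phi)\in\mathcal B(\s)$ with $\Psi(1,W,W)=1$ and
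\[
\Big|\int_KW(a_\br k)\overline{\Phi(k)}\,dk\Big|^2\gg\frac{\delta_B(a_\br)}{Q(\s)}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\rho=\rho_\s$ and $X_0=Q(\s)^2/(4\dim\rho)$. By Lemma~\ref{lm:types} we have $X_0\gg Q(\s)$. Let $\mathcal R$ be the set of $\br$ with $m_\br(\rho)\geq1$ and $X_\br\geq X_0$. For $\br\in\mathcal R$, Lemma~\ref{lm:orbits} gives
\[
Q(\s)\ll X_\br\leq X_{\br^+}\leq4\dim\rho\ll Q(\s).
\]
This proves the inequalities in (1). It also shows that $\br^+$ determines $\br$ up to $O(1)$ possibilities. So Lemma~\ref{lm:orbits} yields $\sum_{\br\in\mathcal R}m_\br(\rho)\ll1$.

Fix a non-zero vector $x\in\rho$. Consider the functions $k\mapsto\xi(\rho(k)x)$, where $\xi$ is a functional transforming under $U(\Z_p)$ by $\boldsymbol\psi_p(a_\br ua_\br^{-1})$. They form a space of dimension at most $m_\br(\rho)$. Let $\mathcal B(\s)$ consist of the pairs $(\br,\Phi)$ with $\br\in\mathcal R$ and $\Phi$ in an orthonormal basis of this space.

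Given $\pi$, embed $\rho$ in its Whittaker model. Let $W$ be the image of $x$, scaled so that $\Psi(1,W,W)=1$. By Lemma~\ref{lm:range}, the sum $\mathcal P(s)=\Psi(s,W,W)/L(s,\pi\times\tilde\pi)$ involves only $X\geq X_0$. By \eqref{eq:LRS} we have $|\mathcal P(1)|\gg1$ and
\[
\frac{\zeta_p(ns)}{L(s,\pi\times\tilde\pi)}=\sum_{i\geq0}b_ip^{-is}\quad\text{with}\quad\sum_{i\geq0}|b_i|p^{-i}\ll1.
\]
In view of \eqref{eq:mass}, the terms with $X\geq X_0$ arise only from $\br\in\mathcal R$. Therefore
\[
1\ll|\mathcal P(1)|\ll\sum_{\br\in\mathcal R}\omega_\br(W)=\sum_{(\br,\Phi)\in\mathcal B(\s)}\frac{X_\br}{\delta_B(a_\br)}\Big|\int_KW(a_\br k)\overline{\Phi(k)}\,dk\Big|^2.
\]
The sum has $O(1)$ terms, so (2) follows.
\end{proof}

The next result will bring in the number of cusps.

\begin{prop}\label{prop:embed}
For $e\geq1$, the $K$-module $\bigoplus_\s\pi_\s^{K_p(p^e)}$ embeds in a direct sum of $O(e^n)$ representations induced from characters of $U(\Z_p)$.
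\end{prop}

\begin{proof}
By \cite[Section~8]{JPSS} and our choice of representatives, $L(s,\pi_\s\times\tilde\pi_{\s'})^{-1}$ is a product of at most $n^2$ factors $1-p^{-t(s+i/2)}$ with integers $1\leq t\leq n$ and $0\leq i\leq2n$. So all these polynomials divide a single polynomial $\Pi(p^{-s})$ of degree $O(1)$.

The Whittaker models of the $\pi_\s$ are linearly independent. We may therefore view an element of the direct sum as a function $W=\sum_\s W_\s$, and we extend $\Psi$ sesquilinearly. Apply Lemma~\ref{lm:range} with $R=p^{en^2}$. It gives $C=C(n)$ such that $\Pi(p^{-s})\Psi(s,W,W)$ is a finite combination of powers $X^s$ with $X\geq p^{-Ce}$.

Let $\mathcal A$ be the set of diagonal matrices $a$ with entries in $p^\Z$ such that
\[
|a_n|\leq1,\qquad|a_j/a_{j+1}|\leq p^e\ \text{ for all }j,\qquad|\det a|\geq p^{-Ce}.
\]
Then $\sharp\mathcal A\ll e^n$. We claim that the $K$-map $W\mapsto(k\mapsto W(ak))_{a\in\mathcal A}$ is injective.

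Let $W$ be in the kernel. By $K_p(p^e)$-invariance, $W$ also vanishes on $aK$ whenever some $|a_j/a_{j+1}|$ exceeds $p^e$. Hence the series $\Pi(p^{-s})\Psi(s,W,W)$ involves only $X<p^{-Ce}$, and so it is zero. For large real $s$ the integrand of $\Psi(s,W,W)$ is non-negative. Thus $W(g)=0$ whenever $e_ng\in\Z_p^n$. For any $g$, the function $i\mapsto W(p^ig)$ on $\Z$ is a finite sum of exponentials that vanishes for large $i$. Therefore $W=0$.
\end{proof}

\section{Archimedean Preliminaries}

Let $\mathcal M$ be the set of $\mu\in\C^n$ with $\sum_i\mu_i=0$, $\{\overline{\mu_i}\}=\{-\mu_i\}$ and $|\Re\mu_i|\leq\theta$. Put
\[
\beta(\mu)=\prod_{i<j}(1+|\mu_i-\mu_j|).
\]
Let $W_\mu^*$ be the completed spherical Whittaker function on $\R_{>0}^{n-1}$, and let $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. Stade's formula \cite{St} states that
\begin{equation}\label{eq:stade}
\int W^*_\mu(y)\overline{W^*_{\mu'}(y)}\det(y)^s\,d^*y=\frac{c_n}{\Gamma_\R(ns)}\prod_{i,j}\Gamma_\R(s+\mu_i+\overline{\mu_j'})
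\end{equation}
for large $\Re s$. For $\mu,\mu'\in\mathcal M$ it holds, with absolute convergence, in $\Re s>2\theta$. This follows from Landau's lemma if $\mu=\mu'$, and then from Cauchy--Schwarz in general. Let $W_\mu$ be the positive multiple of $W^*_\mu$ for which $|W_\mu(y)|^2\det(y)\,d^*y$ is a probability measure.

We first show that this measure is concentrated in a Siegel set, uniformly in $\mu$.

\begin{lemma}\label{lm:siegel}
Let $c_1=\frac12(\frac12-\theta)$. For $\mu\in\mathcal M$, $1\leq j\leq n-1$ and integers $r\geq0$ we have
\[
\int_{y_j\leq e^{-r}}|W_\mu(y)|^2\det(y)\,d^*y\ll e^{-2c_1r}.
\]
\end{lemma}

\begin{proof}
For $t\in\R$ let $\boldsymbol\psi^t(u)=e(tu_{j,j+1}+\sum_{i\neq j}u_{i,i+1})$. Identify $L^2(\R_{>0}^{n-1},d^*y)$ with the space of $K_\infty$-fixed vectors in $L^2(Z_+U(\R)\backslash G(\R)^+,\boldsymbol\psi^t)$. A multiplier $\kappa$ as in Section~\ref{sec:mult} then gives operators $\sT^t(\kappa)$ on this space. They have norm $O_\kappa(1)$, and they enlarge supports by $O_\kappa(1)$ in the coordinates $\log y$, uniformly in $t$. In particular they act on all smooth functions, and $\sT^1(\kappa)W_\mu=\kappa(\mu)W_\mu$.

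Let $f,f'\in C_c^\infty(\R_{>0}^{n-1})$, with $f'$ supported in $y_j\leq\eta$. The quantity $\langle\sT^t(\kappa)f,f'\rangle$ depends on $t$ only through a factor $e(ty_ju(x)_{j,j+1})$. Here $x$ lies in the compact support of the distribution attached to $\kappa$, and $u(x)$ is its unipotent Iwasawa coordinate. So this quantity is an entire function of $t$ of exponential type $O_\kappa(\eta)$. On the real line it is $O_\kappa(\Vert f\Vert_2\Vert f'\Vert_2)$. By Bernstein's inequality its derivative there is $O_\kappa(\eta\Vert f\Vert_2\Vert f'\Vert_2)$. Hence
\begin{equation}\label{eq:bernstein}
\big\Vert\one_{y_j\leq\eta}\big(\sT^1(\kappa)-\sT^0(\kappa)\big)\big\Vert\ll_\kappa\eta.
\end{equation}

Let $z\in\R_{>0}^{n-1}$ have $z_j=e^{-1}$ and all other entries $1$. Put $\tau f(y)=\delta_B(\iota(z))^{-1/2}f(zy)$. For $I\subseteq\{1,\ldots,n\}$ with $\sharp I=j$ let $\alpha_I=\exp(-\sum_{i\in I}\mu_i)$, and define symmetric multipliers $\kappa_m$ by
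\[
\prod_I(x-\alpha_I)=\sum_m\kappa_m(\mu)x^m.
\]
For $t=0$ our representation is unitarily induced from the parabolic subgroup with blocks $j$ and $n-j$. The operator $\tau$ is the action of the central element $\iota(z)$ of its Levi subgroup on the inducing representation. On each irreducible spherical inducing datum it acts by one of the corresponding numbers $\alpha_I$. Hence $\sum_m\tau^m\sT^0(\kappa_m)=0$ on $L^2$, and by locality on all smooth functions. It follows that
\begin{equation}\label{eq:recursion}
\prod_I(\tau-\alpha_I)W_\mu=\sum_m\tau^m\big(\sT^1(\kappa_m)-\sT^0(\kappa_m)\big)W_\mu.
\end{equation}

Write $[f]_r^2$ for the integral of $|f|^2\det(y)\,d^*y$ over $e^{-r-1}<y_j\leq e^{-r}$. Then $[\tau f]_r=e^{j/2}[f]_{r+1}$ and $[W_\mu]_r\leq1$. Apply \eqref{eq:bernstein} on unit cubes in $\log y$, where $\det(y)$ varies by a bounded factor, and sum the squares. This shows that $[\,\cdot\,]_r$ of \eqref{eq:recursion} is $O(e^{-r})$.

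Now we remove the factors $\tau-\alpha_I$ one at a time. Suppose that $[f]_0\ll1$, and that $[(\tau-\alpha_I)f]_r\ll e^{-c_1r}$ for $r\geq0$. Since $|\alpha_I|\leq e^{j\theta}$, we get
\[
[f]_{r+1}\leq e^{-2c_1}[f]_r+O(e^{-c_1r}),
\]
and so $[f]_r\ll e^{-c_1r}$. After $\binom nj$ steps we arrive at $[W_\mu]_r\ll e^{-c_1r}$. Summing over $r$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:arch}
There is $c_2=c_2(n)>0$ with the following property. For $\mu\in\mathcal M$ let
\[
\mathcal Y_\mu=\{y\colon y_1,\ldots,y_{n-1}\geq c_2,\ \ c_2\beta(\mu)\leq\det(y)\leq\beta(\mu)/c_2\}.
\]
Then for all $\mu'\in\mathcal M$ with $\Vert\mu-\mu'\Vert\leq c_2$ we have
\[
\Big|\int_{\mathcal Y_\mu}W_{\mu'}(y)\overline{W_\mu(y)}\det(y)\,d^*y\Big|\geq\frac14.
\]
\end{prop}

\begin{proof}
For fixed $s>2\theta$, \eqref{eq:stade} and Stirling's formula give
\[
\int|W_\mu(y)|^2\det(y)^s\,d^*y\asymp_s\beta(\mu)^{s-1}.
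\]
Use Markov's inequality with $s=2$ and $s=\frac12+\theta$, together with Lemma~\ref{lm:siegel}. For small $c_2$ it follows that $\mathcal Y_\mu$ has measure at least $\frac12$ with respect to $|W_\mu|^2\det(y)\,d^*y$.

Let $l(z)=\log\Gamma_\R(1+z)$. Its second derivative is bounded on $|\Re z|\leq2\theta$. In $L^2(\det(y)\,d^*y)$, formula \eqref{eq:stade} shows that $|\langle W_\mu,W_{\mu'}\rangle|^2$ is the exponential of
\[
\sum_{i,j}\big(l(\mu_i+\overline{\mu'_j})+l(\mu'_i+\overline{\mu_j})-l(\mu_i+\overline{\mu_j})-l(\mu_i'+\overline{\mu'_j})\big)\ll\Vert\mu-\mu'\Vert^2.
\]
For small $c_2$, a unimodular multiple of $W_{\mu'}$ is therefore within distance $\frac14$ of $W_\mu$. The proposition follows.
\end{proof}

\section{The Density Estimate}

By a \emph{class of level $q$} we mean a tuple $\s=(\s_p)_{p\mid q}$ of inertial classes with non-zero $K_p(q)$-fixed vectors. We put $\pi_\s=\bigotimes_{p\mid q}\pi_{\s_p}$ and $Q(\s)=\prod_{p\mid q}Q(\s_p)$. By \eqref{eq:planch} we have $Q(\s)\leq q^{O(1)}$. Below, a bounded factor for each prime $p\mid q$ is absorbed into $q^\epsilon$.

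\begin{theorem}\label{th:inertial}
Let $\s$ be a class of level $q$, let $v\nmid q$ be a place, and let $\nu\in\mathcal M$. Let $\mathcal F$ be the set of cuspidal representations $\pi$ such that:
\begin{itemize}
\item $\pi_p\in\s_p$ for $p\mid q$, and $\pi_p$ is unramified for $p\nmid q$;
\item $\pi_\infty$ has a $K_\infty$-fixed vector, and $\Vert\mu_\infty(\pi)-\nu\Vert\leq1$;
\item $\sigma_v(\pi)\geq\sigma$.
\end{itemize}
Then
\[
\sharp\mathcal F\ll_{n,v,\epsilon}(q\beta(\nu))^\epsilon\,\big(Q(\s)\beta(\nu)\big)^{1-2\sigma}.
\]
\end{theorem}

\begin{proof}
Write $Q=Q(\s)$ and $\beta=\beta(\nu)$. For $\pi\in\mathcal F$ and $p\mid q$ choose $W_{\pi,p}$ and $(\br_p,\Phi_p)$ as in Proposition~\ref{prop:local}. We pass to a subset of relative size $\gg q^{-\epsilon}$ on which the pairs $(\br_p,\Phi_p)$ do not depend on $\pi$. We may also assume that all $\mu_\infty(\pi)$ are within $c_2$ of a single $\mu\in\mathcal M$. Then $\beta(\mu)\asymp\beta$. Put $a=(a_{\br_p})_{p\mid q}\in T(\A)$, and regard $\Phi=\bigotimes_{p\mid q}\Phi_p$ as a unit vector in $L^2(K_\fin)$.

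Let $\phi_\pi\in\pi$ be the cusp form whose Whittaker function is the product of $W_{\mu_\infty(\pi)}$, of the $W_{\pi,p}$ for $p\mid q$, and of the spherical functions with value $1$ at the identity for $p\nmid q$. It is $K_v$-invariant. The Rankin--Selberg method \cite[Section~4]{JS} shows that $\Vert\phi_\pi\Vert^2$ is a constant depending on $n$ times
\[
\underset{s=1}{\rm Res}\ \prod_{p\nmid q}L(s,\pi_p\times\tilde\pi_p).
\]
By \cite{Li}, the residue of $L(s,\pi\times\tilde\pi)$ is bounded by any fixed positive power of its analytic conductor, which is $\asymp(Q\beta)^2$. Together with \eqref{eq:LRS} this gives
\begin{equation}\label{eq:norm}
\Vert\phi_\pi\Vert^2\ll(q\beta)^\epsilon.
\end{equation}

For a $K_\infty$-invariant cusp form $\phi$ with Whittaker function $W_\phi$ define
\[
\mathcal L(\phi)=\delta_B(a)^{-\frac12}\int_{\mathcal Y_\mu}\int_{K_\fin}W_\phi(\iota(y)ak)\,\overline{W_\mu(y)\Phi(k)}\,\det(y)\,dk\,d^*y.
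\]
Propositions~\ref{prop:local} and~\ref{prop:arch} give $|\mathcal L(\phi_\pi)|^2\gg q^{-\epsilon}Q^{-1}$. Multiply each $\phi_\pi$ by a unimodular constant so that $\mathcal L(\phi_\pi)>0$, and put $\phi=\sum_\pi\phi_\pi$. Then
\begin{equation}\label{eq:lower}
|\mathcal L(\phi)|^2\gg q^{-\epsilon}Q^{-1}(\sharp\mathcal F)^2.
\end{equation}

On the other hand, by Cauchy--Schwarz,
\[
|\mathcal L(\phi)|^2\ll\beta\int_{\mathcal Y_\mu}\int_{K_\fin}\int_{U(\Q)\backslash U(\A)}|\phi(u\iota(y)ak)|^2\,\delta_B(a)^{-1}\,du\,dk\,d^*y.
\]
Up to a constant, the triple integral is the integral of $|\phi|^2$ over the subset $U(\A)\iota(\mathcal Y_\mu)aK_\infty K_\fin$ of $Z_+U(\Q)\backslash G(\A)$. This subset maps at most $2^n$-to-one to $Z_+B(\Q)\backslash G(\A)$. On it, the $j$-th simple root has adelic absolute value $y_j\prod_{p\mid q}p^{r_{p,j}}$. This is $\gg_n1$, since every factor $p^{r_{p,j}}$ is at least $c_0$, and is at least $1$ when $p>1/c_0$. By the finiteness property of Siegel sets, our subset therefore maps to $[G]$ with fibres of size $O_n(1)$.

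Moreover, on this subset we have $H\geq H_{E_1}=\det(y)|\det a|_\A\geq X$, where
\[
X=c_2\,\beta(\mu)\prod_{p\mid q}X_{\br_p},\qquad q^{-\epsilon}Q\beta\ll X\ll q^\epsilon Q\beta.
\]
We apply Theorem~\ref{th:decay}, or the trivial bound if $X<1$. With \eqref{eq:norm} and orthogonality we get
\[
|\mathcal L(\phi)|^2\ll\beta\,\Vert\one_{H\geq X}\phi\Vert^2\ll(q\beta)^\epsilon\,\beta\,(Q\beta)^{-2\sigma}\,\sharp\mathcal F.
\]
Comparison with \eqref{eq:lower} proves the theorem.
\end{proof}

\begin{proof}[Proof of \eqref{eq:cuspform}]
Let $q$ be minimal such that $\Gamma$ contains the principal congruence subgroup of level $q$. Then $q\ll\V_\Gamma^{O(1)}$ by \cite[Section~6.1]{LS}, so factors $q^\epsilon$ are admissible. Let $\overline\Gamma$ be the image of $\Gamma$ in $\SL_n(\Z/q\Z)$, and let $K_\Gamma$ be the preimage of $\overline\Gamma$ in $K_\fin$. With Euler's function $\varphi$ we have
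\[
[K_\fin:K_\Gamma]=\varphi(q)\V_\Gamma,\qquad\sharp\big(U(\widehat\Z)\backslash K_\fin/K_\Gamma\big)=\varphi(q)h_\Gamma.
\]
For a class $\s$ of level $q$ put $D(\s)=\dim\pi_\s^{K_\Gamma}$. Applying \eqref{eq:planch} to the irreducible constituents of ${\rm Ind}_{K_\Gamma}^{K_\fin}1$, we get
\begin{equation}\label{eq:sum1}
\sum_\s Q(\s)D(\s)\ll q^\epsilon\varphi(q)\V_\Gamma.
\end{equation}
Next take the tensor product over $p\mid q$ of the embeddings in Proposition~\ref{prop:embed}, and pass to $K_\Gamma$-invariants. Each induced representation contributes at most the number of double cosets. Hence
\begin{equation}\label{eq:sum2}
\sum_\s D(\s)\ll q^\epsilon\varphi(q)h_\Gamma.
\end{equation}

By strong approximation, $[G]/K_\infty K_\Gamma$ has $\varphi(q)$ components. They are indexed by the determinants of elements $x\in G(\Z/q\Z)$, and the corresponding lattice is the preimage of $x\overline\Gamma x^{-1}$ in $\SL_n(\Z)$. If the determinant is an $n$-th power, we can take $x$ central. So $\gg q^{-\epsilon}\varphi(q)$ of these lattices are equal to $\Gamma$.

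Cover $\{\mu\in\mathcal M\colon\Vert\mu\Vert\leq M\}$ by $O(M^{n-1})$ unit balls, on which $\beta\ll M^{n(n-1)/2}$. Multiplicity one and Theorem~\ref{th:inertial} with $v=\infty$ give
\[
\varphi(q)N_\Gamma(\sigma;M)\ll(qM)^\epsilon M^{n-1+\frac{n(n-1)}2(1-2\sigma)}\sum_\s D(\s)Q(\s)^{1-2\sigma}.
\]
The exponent of $M$ equals $d-n(n-1)\sigma$. By H\"older's inequality, \eqref{eq:sum1} and \eqref{eq:sum2}, the sum is $\ll q^\epsilon\varphi(q)\V_\Gamma^{1-2\sigma}h_\Gamma^{2\sigma}$.
\end{proof}

\section{Applications}\label{sec:app}

To deduce Theorem~\ref{th:borel} and \eqref{eq:allgroups} we have to count cusps. In this section $\overline G=\SL_n(\Z/q\Z)$. We write $\overline U\subseteq\overline B$ for its unipotent upper triangular and upper triangular subgroups, and $\overline B^g=g^{-1}\overline Bg$. Note that $|\overline G|\ll q^\epsilon|\overline U||\overline B|$.

\begin{lemma}\label{lm:intersection}
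We have
\[
\frac1{|\overline G|}\sum_{g\in\overline G}|\overline U\cap\overline B^g|^{\frac12}\ll q^\epsilon.
\]
\end{lemma}

\begin{proof}
The left hand side is multiplicative, so let $q=p^e$. Let $\mathfrak u$, $\mathfrak b$, $\mathfrak g$ be the Lie algebras of $U$, $B$, $G$ over $\Z_p$. For $k\in K_p$ let $J(k)$ be the $p$-adic absolute value of the determinant of the map $\mathfrak u\to\mathfrak g/k^{-1}\mathfrak bk$. Via $u\mapsto u-1$, the group $\overline U\cap\overline B^k$ is in bijection with the kernel of this map modulo $q$. Its order is thus at most $\min(q^{n^2},J(k)^{-1})$. It suffices to show that $\int_{K_p}J(k)^{-s}dk\ll_s1$ for $0<s<\frac12$, uniformly in $p$.

View $J$ as a function on the flag variety $B(\Q_p)\backslash G(\Q_p)$. It is the Jacobian at $u=1$ of the orbit map $u\mapsto B(\Q_p)ku$. In the coordinates $w_lu$ on the big cell, the $K_p$-invariant probability measure is therefore $c\,J(w_lu)\,du$ with $c\asymp1$. It is also proportional to $\delta_B(w_lu)\,du$, where $\delta_B$ is extended by the Iwasawa decomposition. Both densities equal $1$ at $u=1$, so $J(w_lu)=\delta_B(w_lu)$. The Gindikin--Karpelevich formula \cite{La} now gives
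\[
\int_{K_p}J(k)^{-s}dk=c\int_{U(\Q_p)}\delta_B(w_lu)^{1-s}du=c\prod_{i<j}\frac{\zeta_p((1-2s)(j-i))}{\zeta_p(1+(1-2s)(j-i))}\ll_s1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:borel}]
The number $h_{\Gamma_2(q)}=\sharp(\overline U\backslash\overline G/\overline B)$ is multiplicative in $q$, and it equals $n!$ at primes. For every $q$, Lemma~\ref{lm:intersection} gives
\[
h_{\Gamma_2(q)}=\sum_{g\in\overline G}\frac{|\overline U\cap\overline B^g|}{|\overline U||\overline B|}\ll q^\epsilon|\overline U|^{\frac12}.
\]
Using this for $q_2$, we find $h_{\Gamma_2(q)}\ll q^\epsilon q_2^{n(n-1)/4}$. The main estimate now follows from \eqref{eq:cuspform}. For the last assertion note that $n(n-1)\geq d$.
\end{proof}

For general congruence subgroups, a power saving with an exponent depending on the group follows from the work of Finis and Lapid \cite{FL}. We need an explicit exponent. The following one is attained by the principal congruence subgroups.

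\begin{prop}\label{prop:cusps}
Every congruence subgroup $\Gamma\subseteq\SL_n(\Z)$ satisfies
\[
h_\Gamma\ll_{n,\epsilon}\V_\Gamma^{\frac{n+2}{2n+2}+\epsilon}.
\]
\end{prop}

\begin{proof}
Let $q$ and $\overline\Gamma$ be as in the proof of \eqref{eq:cuspform}, and write $\V=\V_\Gamma$. We have $h_\Gamma=\sum_\chi h_\chi$, where $\chi$ runs over the characters of $\overline B/\overline U$ and
\[
h_\chi=\dim\big({\rm Ind}_{\overline B}^{\overline G}\chi\big)^{\overline\Gamma}.
\]
Each $\chi$ comes from $\varphi(q)$ tuples $(\chi_1,\ldots,\chi_n)$ of Dirichlet characters modulo $q$. Let $q_{ij}$ be the conductor of $\chi_i/\chi_j$, and put $Q(\chi)=\prod_{i<j}q_{ij}$. A tuple determines a principal series class $\s$ with $Q(\s)=Q(\chi)$ and $D(\s)=h_\chi$, and each class arises from $O(q^\epsilon)$ tuples. For $R\geq1$, the bound \eqref{eq:sum1} thus gives
\begin{equation}\label{eq:large}
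\sum_{Q(\chi)>R}h_\chi\ll q^\epsilon\,\V/R.
\end{equation}

Let $\mathcal X$ be the set of $\chi$ with $Q(\chi)\leq R$. Since $\prod_i\prod_{j\neq i}q_{ij}=Q(\chi)^2$, for each $\chi\in\mathcal X$ there is an $i$ with $\prod_{j\neq i}q_{ij}\leq R^{2/n}$. The quotients $\chi_j/\chi_i$ determine $\chi$. Hence $\sharp\mathcal X\ll q^\epsilon R^{2/n}$.

For $x\in\overline G/\overline\Gamma$ let $f(x)$ be the number of $\chi\in\mathcal X$ that are trivial on the stabilizer of $x$ in $\overline B$, divided by $|\overline Bx|$. Then $\sum_{\chi\in\mathcal X}h_\chi=\sum_xf(x)$. In total, $|\overline Bx|/|\overline Ux|$ characters of $\overline B/\overline U$ are trivial on this stabilizer. Therefore
\[
f(x)\leq\frac1{|\overline Ux|}\qquad\text{and}\qquad f(x)\leq\frac{\sharp\mathcal X}{|\overline Bx|}.
\]
After conjugating $\Gamma$, we may assume that the trivial coset has the smallest $\overline U$-orbit. We multiply the two bounds and use $|S_1||S_2|\leq|\overline\Gamma||S_1\cap S_2|$ for subgroups $S_1,S_2\subseteq\overline\Gamma$. This gives
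\[
f(g\overline\Gamma)^2\leq\sharp\mathcal X\,\frac{|\overline U\cap\overline\Gamma|\,|\overline B^g\cap\overline\Gamma|}{|\overline U||\overline B|}\leq\sharp\mathcal X\,\frac{|\overline\Gamma|\,|\overline U\cap\overline B^g|}{|\overline U||\overline B|}\ll q^\epsilon R^{\frac2n}\,\frac{|\overline U\cap\overline B^g|}{\V}.
\]
Lemma~\ref{lm:intersection} now shows that $\sum_xf(x)\ll q^\epsilon R^{1/n}\V^{1/2}$. Combine this with \eqref{eq:large} and choose $R=\V^{n/(2n+2)}$.
\end{proof}

Inserting Proposition~\ref{prop:cusps} in \eqref{eq:cuspform} gives
\[
N_\Gamma(\sigma;M)\ll M^{d-n(n-1)\sigma+\epsilon}\,\V_\Gamma^{1-\frac n{n+1}\sigma+\epsilon}.
\]
As $n(n-1)\geq d$, this implies \eqref{eq:allgroups} and completes the proof of Theorem~\ref{th:general}.

\end{document}
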